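\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\epsilon}
\newcommand{\base}{\mathrm{base}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\allowdisplaybreaks

\begin{document}

\title{Near-Optimal Policies for Joint Replenishment and\\ One-Warehouse Multi-Retailer Systems with Arbitrary Demands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The joint replenishment problem and the one-warehouse multi-retailer problem are the basic multi-item extensions of the Wagner--Whitin model, in which demands vary arbitrarily over $T$ periods and holding costs are linear. Joint replenishment is known to admit approximation schemes when demands are stationary. For arbitrary demands, the best known ratios are $1.791$ for joint replenishment \citep{BienkowskiBCJNS14} and $1.8$ for one-warehouse multi-retailer systems \citep{LeviRSS08}.

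We show that both problems can be approximated within any factor $1+\eps$ in polynomial time, and we determine how the running time must depend on $\eps$:
\begin{itemize}
\item {\em An approximation scheme for arbitrary demands}: We give a deterministic algorithm that runs in $T^{2^{O(1/\eps)}}\cdot|{\cal I}|^{O(1)}$ time, where $|{\cal I}|$ is the input size. It makes no assumption on the demands, the number of retailers, or the magnitudes of the costs. Warehouse ordering costs may vary over time.
\item {\em Matching lower bounds}: Under the Gap Exponential Time Hypothesis, an exponent of $2^{\Omega(1/\eps)}$ is necessary, even for joint replenishment with identical cost parameters for all items. Moreover, with a third level of ordering costs, there is no approximation scheme unless $\mathrm{P}=\mathrm{NP}$.
\end{itemize}
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
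\section{Introduction}

\citet{WagnerW58} showed how to optimally replenish a single item whose demand changes from one period to the next. When many items share a fixed ordering cost, or many retailers share a warehouse, the individual schedules have to be coordinated, and the problem becomes NP-hard. These two models, joint replenishment and the one-warehouse multi-retailer problem, have been studied since the 1960s. We refer to \citet{AksoyE88}, \citet{Zipkin00}, and \citet{KhoujaG08} for background and applications.

What is known about approximating them depends heavily on the demands. For stationary demands, power-of-2 policies come within about $2\%$ of optimal in continuous time \citep{Roundy85}, and joint replenishment admits approximation schemes \citep{NonnerS13,Segev25}. For arbitrary demands, the best guarantees leave a gap of about $80\%$. This paper closes that gap.

\subsection{Model formulation}\label{subsec:model}

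\paragraph{The one-warehouse multi-retailer problem.} There are $n$ retailers and $T\ge2$ periods. Retailer $i$ has a demand of $d_{it}\geq0$ units in period $t\in[T]$, which must be met on time. The warehouse pays $K_{0,r}$ for ordering from an outside supplier in period $r$. Retailer $i$ pays $K_i$ whenever it orders from the warehouse. Orders are uncapacitated and arrive immediately, and there is no initial stock. Keeping one unit destined for retailer $i$ for one period costs $g_i$ at the warehouse and $h_i$ at the retailer. Thus a unit that reaches the warehouse in period $r$, reaches the retailer in period $s\ge r$, and is consumed in period $t\ge s$ has a holding cost of
\[ g_i\cdot(s-r)+h_i\cdot(t-s)\ . \]
The goal is to minimize the sum of ordering and holding costs. All parameters are non-negative rationals, and every retailer has some positive demand. As usual, the demands are listed period by period, so the input size $|{\cal I}|$ is at least $nT$.

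\paragraph{The joint replenishment problem.} Here the warehouse keeps no stock, meaning that $r=s$. Retailers are then called items, and warehouse orders are called joint orders. When $g_i\ge h_i$, moving an order of retailer $i$ back to the most recent warehouse order never increases the cost, and $g_i$ becomes irrelevant. We may therefore assume that $g_i\le h_i$ for all $i$, and treat joint replenishment as the special case $g_i=h_i$.

\paragraph{The objective as a set function.} A set $X\subseteq[T]$ of warehouse ordering periods is {\em feasible} if its first element is no later than the first positive demand. Given such a set, let $f_i(X)$ be the minimum cost attributable to retailer $i$, consisting of its ordering cost and the holding cost of its units at both locations. This is a single-item problem, which dynamic programming solves in polynomial time. It remains to minimize
\[ F(X)~=~\sum_{r\in X}K_{0,r}+\sum_{i\in[n]}f_i(X) \]
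over feasible sets $X$.

\subsection{Known results and open questions}

\paragraph{Approach 1: Exact algorithms and time partitioning.} The early algorithms of \citet{Zangwill66} and \citet{Veinott69} take time exponential in $n$ or in $T$. \citet{FedergruenT94} split the horizon into short intervals and solve each one exactly. They obtain $\eps$-optimal joint replenishment policies under uniform bounds on the demand and cost parameters.

\paragraph{Approach 2: Constant-factor approximations.} Without such bounds, \citet{LeviRS06} gave a primal-dual $2$-approximation for joint replenishment. \citet{LeviRSS08} obtained a ratio of $1.8$ for the one-warehouse multi-retailer problem by LP rounding, and \citet{GayonMRS17} gave fast combinatorial $2$-approximations. \citet{BienkowskiBCJNS14} improved the ratio for joint replenishment to $1.791$. These algorithms also handle more general holding costs. To our knowledge, no better ratios were known for linear holding costs; see \citet{LeviPZ26} for a recent review.

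\paragraph{Approach 3: Schemes for stationary demands.} For joint replenishment with demands and costs that do not change over time, \citet{Segev14} gave a quasi-polynomial-time approximation scheme. \citet{NonnerS13} gave an efficient polynomial-time approximation scheme (EPTAS), in which the exponent of the input size does not depend on $\eps$. They also treated non-stationary demands in a different model, with constant-size order capacities. \citet{Segev25} improved the running time for stationary demands to $2^{\tilde O(1/\eps^4)}\cdot(nT)^{O(1)}$ and extended the result to continuous time. He also asked about schemes for related models, naming the one-warehouse multi-retailer problem first. Under stationary demands, each item has one natural time scale throughout the horizon, and evenly spaced grids lose little. Both properties fail for arbitrary demands.

\paragraph{Hardness results.} Both problems are NP-hard \citep{ArkinJR89}. Joint replenishment is APX-hard when holding costs are replaced by time windows \citep{NonnerS09,BienkowskiBCDNSSY15}. In those instances, the holding cost of a demand jumps from zero to infinity, so they do not settle the case of linear costs.

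\paragraph{Open questions.} These results leave three questions.
\begin{enumerate}
\item {\em Arbitrary demands}: Does joint replenishment with linear holding costs admit a polynomial-time approximation scheme, or is it APX-hard?
\item {\em Richer systems}: Is there such a scheme when the warehouse can keep stock? What about systems with more levels?
\item {\em Dependence on the accuracy}: If a scheme exists, can it be an EPTAS, as in the stationary case?
\end{enumerate}

\subsection{Main contributions}

We answer all three questions. Our main result is the following.

\begin{theorem}\label{thm:ptas}
For any $\eps\in(0,1]$, the one-warehouse multi-retailer problem, and hence the joint replenishment problem, can be approximated within factor $1+\eps$ by a deterministic algorithm that runs in $T^{2^{O(1/\eps)}}\cdot|{\cal I}|^{O(1)}$ time.
\end{theorem}

We construct a function $\hat F$ that is within a factor $1\pm O(\eps)$ of $F$ on {\em every} feasible set, and then minimize $\hat F$ exactly.

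\paragraph{First milestone: Localizing retailer costs.} In Section~\ref{sec:localize}, we write $f_i(X)$ as an explicit term plus the cost of a single-item problem on a time axis that is distorted by $X$. We then approximate the latter by a sum over intervals called pieces. The pieces depend on the retailer but not on $X$. Each one tolerates timing errors that are proportional to the distance from its last period.

\paragraph{Second milestone: A short summary of the warehouse orders.} In Section~\ref{sec:summary}, we show that $2^{O(1/\eps)}\cdot\log T$ bits of information about $X$ suffice to evaluate all pieces that end in a given period. The difficulty is that delaying a warehouse order by one period can make it miss a large demand, so $f_i$ has no continuity in the ordering times. We handle this by choosing the rounding points adaptively, as quantiles of an aggregate value function. A shortest path computation then minimizes $\hat F$.

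We use two familiar ideas. Averaging over shifted partitions comes from \citet{HochbaumM85} and \citet{Baker94}. Recording distant objects at a coarser resolution is standard in geometric approximation schemes \citep{Arora98,AroraRR98} and in exponential histograms \citep{DatarGIM02}.

\paragraph{Third milestone: Matching lower bounds.} In Section~\ref{sec:lower}, we show that the exponent in Theorem~\ref{thm:ptas} has the right form. In particular, the stationary schemes cannot be extended to an EPTAS for arbitrary demands, assuming the Gap Exponential Time Hypothesis (Gap-ETH).

\begin{theorem}\label{thm:lower}
Under Gap-ETH, there is a constant $c>0$ such that, for every sufficiently small $\eps>0$, the joint replenishment problem cannot be approximated within factor $1+\eps$ in $O(|{\cal I}|^{2^{c/\eps}})$ time. This holds even when $K_{0,r}=2$, $K_i=3$, and $h_i=1$ for all $r$ and $i$.
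\end{theorem}

The same gadget rules out two natural extensions of Theorem~\ref{thm:ptas}.

\begin{theorem}\label{thm:apx}
Each of the following variants of joint replenishment, with linear holding costs and time-invariant cost parameters, is NP-hard to approximate within some constant factor greater than $1$:
\begin{enumerate}
\item The input lists only the periods with positive demand, with their indices written in binary.
\item The items are partitioned into families, and each order pays an additional fixed cost for every family that it involves.
\end{enumerate}
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Localizing Retailer Costs}\label{sec:localize}

Throughout Sections~\ref{sec:localize} and~\ref{sec:summary}, let $m=\lceil423/\eps\rceil$. Intervals consist of integers unless stated otherwise. We add a dummy period $0$ with no demand. For a feasible set $X$, let
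\[ \pi(t)~=~\max\{r\in X\cup\{0\}:r\le t\}\ . \]
In this section we fix $X$ and a retailer $i$, and we mostly omit the index $i$. The weights, markers, and pieces defined below do not depend on $X$.

\subsection{Step 1: Effective dates}\label{subsec:dates}

Suppose that $K>0$ and $h>0$, and let $\gamma=g/h\in[0,1]$. The {\em effective date} of period $s$ is
\[ e(s)~=~(1-\gamma)\cdot s+\gamma\cdot\pi(s)\ . \]
This function is non-decreasing, and $e(s)\le s$. A retailer order in period $s$ should draw on the warehouse order $\pi(s)$. A unit in this order that is consumed in period $t$ then costs
\[ h\cdot(t-e(s))~=~g\cdot(t-\pi(t))+h\cdot(e(t)-e(s))\ . \]
Since $e$ is non-decreasing, each demand should use the latest available retailer order, and each order can be postponed to the first positive demand that it serves. In particular, we may place the first order in the first period of positive demand, denoted by $\tau_0$.

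\paragraph{An auxiliary lot-sizing problem.} Consider weights $w_t\geq0$, and write $w(I)=\sum_{t\in I}w_t$. A {\em plan} for an interval $I$ is a set of orders $Y\subseteq I$ that contains the first period of $I$. This first order is {\em free}, and all others are {\em paid}. Period $t$ is served by the order $s_Y(t)=\max\{s\in Y:s\le t\}$. For any non-decreasing function $e$, define
\[ R(e,I)~=~\min_Y\Big\{K\cdot(|Y|-1)+\sum_{t\in I}w_t\cdot\big(e(t)-e(s_Y(t))\big)\Big\}\ , \]
with $R(e,\emptyset)=0$. Let $R_i(X)$ denote the value of $R(e,[\tau_0,T])$ for the weights $hd_t$. We have shown that
\begin{equation}\label{eq:split}
f_i(X)~=~K_i+\sum_{t\in[T]}g_id_{it}\cdot(t-\pi(t))+R_i(X)\ .
\end{equation}
If $K_i=0$ or $h_i=0$, then \eqref{eq:split} holds with $R_i(X)=0$. Such retailers need no further treatment and will have no pieces.

\begin{claim}\label{clm:basic}
For any weights and any non-decreasing $e$:
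\begin{enumerate}
\item[(a)] If $I_1,\ldots,I_q$ are disjoint subintervals of $I$, then $\sum_jR(e,I_j)\le R(e,I)$.
\item[(b)] If $e'-e$ is non-decreasing on $I$, then $R(e,I)\le R(e',I)$.
\item[(c)] If an order $s$ of an optimal plan serves all of $[a,a']$, then $w([a,a'])\cdot(e(a)-e(s))\le K$.
\end{enumerate}
\end{claim}
\begin{proof}
For (a), restrict an optimal plan to each $I_j$ and add the free order. For (b), every plan costs at least as much under $e'$ as under $e$. If (c) failed, adding an order at $a$ would improve the plan.
\end{proof}

\subsection{Step 2: Bounded weights}

From now on, $R(\cdot,\cdot)$ refers to the truncated weights $w_t=\min\{hd_t,mK\}$, with $w_t=0$ for $t>T$. Let
\[ \base(I)=\sum_{t\in I}w_t\cdot(t-e(t))\ ,\qquad R^*=R(e,[\tau_0,T])\ ,\qquad f=K+\base([\tau_0,T])+R^*\ . \]
Clearly $f\le f_i(X)$. If $Y^*$ is a plan that attains $R^*$, then
\begin{equation}\label{eq:f}
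f~=~K\cdot|Y^*|+\sum_{t\in[\tau_0,T]}w_t\cdot\big(t-e(s_{Y^*}(t))\big)\ .
\end{equation}

\begin{lemma}\label{lem:cap}
$R^*\le R_i(X)\le R^*+f/m$.
\end{lemma}
\begin{proof}
The first inequality is immediate. For the second, add to $Y^*$ an order at every $t\notin Y^*$ with $hd_t>mK$. Every truncated period now serves itself, so restoring its weight costs nothing. Each added order costs $K$. The corresponding period contributes at least $mK$ to \eqref{eq:f}, since $e(s_{Y^*}(t))\le t-1$.
\end{proof}

\subsection{Step 3: Markers}

We cut the horizon into segments whose lengths adapt to the demand, but at most double from one segment to the next. Set $\ell_{-1}=T$. For $k=0,1,\ldots$, as long as $\tau_k\le T$, let $\ell_k$ be the largest integer $\ell\in[1,2\ell_{k-1}]$ for which
\[ (\ell-1)\cdot w([\tau_k,\tau_k+\ell))~\le~K\ , \]
and set $\tau_{k+1}=\tau_k+\ell_k$. This yields {\em markers} $\tau_0<\cdots<\tau_\nu$, with $\tau_{\nu-1}\le T<\tau_\nu$, and {\em segments} $S_k=[\tau_k,\tau_{k+1})$. By convention, $\tau_k=\tau_0$ for $k<0$ and $\tau_k=\tau_\nu$ for $k>\nu$.

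Segment $k$ is {\em doubling} if $\ell_k=2\ell_{k-1}$, and {\em blocked} otherwise. If $\nu\ge2$, then segment $0$ is blocked. Let
\[ H_k=[\tau_k,\tau_{k+1}]\qquad\text{and}\qquad\mu_k=\min\{2K,\ \ell_k\,w(H_k)\}\ . \]
For a blocked segment, the maximality of $\ell_k$ gives $\ell_kw(H_k)>K$. If $\ell_k\ge2$, then $\ell_kw(S_k)\le2K$, and if $\ell_k=1$, then $\ell_kw(S_k)\le mK$. Consequently,
\begin{equation}\label{eq:mu}
K\le\mu_k\ \text{ if $k$ is blocked},\qquad \ell_kw(S_k)\le\mu_k\ \text{ if $k$ is doubling},\qquad \ell_kw(S_k)\le\frac m2\,\mu_k\ \text{ always}.
\end{equation}

\begin{lemma}\label{lem:mu}
$\sum_{k=0}^{\nu-1}\mu_k\le6f$.
\end{lemma}
\begin{proof}
If $Y^*$ has an order in $[\tau_{k-1},\tau_{k+1}]$, charge $\mu_k\le2K$ to this order. This case includes $k=0$. Otherwise, every $t\in H_k$ contributes at least $w_t\ell_{k-1}\ge w_t\ell_k/2$ to \eqref{eq:f}, so $\mu_k$ is at most twice the contribution of $H_k$. Each order is charged at most three times, and each period lies in at most two of the sets $H_k$.
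\end{proof}

\subsection{Step 4: The cost of cutting at markers}

Write $R[a,a')=R(e,[a,a')\cap[T])$. For $1\le k\le\nu-1$, the benefit of a free order at the marker $\tau_k$ is measured by
\[ \eta_k~=~R[\tau_0,\tau_{k+m})-R[\tau_0,\tau_k)-R[\tau_k,\tau_{k+m})\ . \]
Each $\eta_k$ is at most $K$, but the number of markers can be much larger than $f/K$. The next lemma shows that the total is nevertheless $O(f)$.

\begin{lemma}\label{lem:cut}
$\sum_{k=1}^{\nu-1}\eta_k\le70f$.
\end{lemma}
\begin{proof}
Fix optimal plans for $R[\tau_0,\tau_k)$ and $R[\tau_k,\tau_{k+m})$. Let $s_k$ be the last order of the first plan, and let $D_k$ be the weight served by the free order of the second. We can join these plans either by paying for the order at $\tau_k$ or by letting $s_k$ serve its periods. Hence
\begin{equation}\label{eq:join}
\eta_k~\le~\min\big\{K,\ (\tau_k-e(s_k))\cdot D_k\big\}\ .
\end{equation}

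Consider a blocked segment $j$, and let $j+1,\ldots,j+q$ be the maximal run of doubling segments that follows it, possibly with $q=0$. Assign to $j$ the indices $k\le\nu-1$ in $[j+1,j+q+1]$. Every $k\in[1,\nu-1]$ is assigned exactly once. The indices $j+1$ and $j+q+1$ together contribute at most $2K$. It remains to consider $k\in[j+2,j+q]$. For these, $\ell_k=2^{k-j}\ell_j$, $\tau_k-\tau_j<\ell_k$, and $H_j\subseteq[\tau_0,\tau_k)$.

\medskip\noindent{\em Bounding $\tau_k-e(s_k)$.} Choose $a\in H_j$ such that both $[\tau_j,a]$ and $[a,\tau_{j+1}]$ have weight at least $w(H_j)/2>K/(2\ell_j)$. Every $t\in[\tau_j,a]$ has $t-e(t)\ge\tau_j-e(a)$, and so
\[ \tau_j-e(a)~\le~2\ell_j\cdot\base(H_j)/K\ . \]
Moreover, $e(a)-e(s_k)\le2\ell_j$. This is trivial if $s_k\ge a$. Otherwise, $s_k$ serves $[a,\tau_{j+1}]$ and Claim~\ref{clm:basic}(c) applies. Altogether,
\[ \tau_k-e(s_k)~\le~\ell_k+2\ell_j\cdot\big(1+\base(H_j)/K\big)\ . \]
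Call $k$ {\em early} if $2^{k-j-1}<1+\base(H_j)/K$. This implies $1\le k-j-1<\base(H_j)/K$, so the early indices contribute at most $\base(H_j)$ in total. All other indices satisfy $\tau_k-e(s_k)\le2\ell_k$.

\medskip\noindent{\em Bounding $D_k$.} Let $L_j=\ell_{j+q}$ and $z_j=\tau_{j+q+1}$, so that $e(\tau_k)\le\tau_k\le z_j-L_j$. Among the periods served by the free order at $\tau_k$, those with $e(t)\ge z_j-L_j/2$ form an interval, whose weight is at most $2K/L_j$ by Claim~\ref{clm:basic}(c). Let $W_j$ be the total weight of all periods $t\ge z_j$ with $e(t)<z_j-L_j/2$. Then
\[ D_k~\le~\sum_{k'=k}^{j+q}w(S_{k'})+\frac{2K}{L_j}+W_j\ . \]

\medskip\noindent{\em Summing up.} The lengths $\ell_k$ double along the run. By \eqref{eq:join} and \eqref{eq:mu}, the indices that are not early contribute at most
\[ \sum_{k=j+2}^{j+q}2\ell_kD_k~\le~4\sum_{k'=j+1}^{j+q}\mu_{k'}+8K+4L_jW_j\ . \]
Thus the indices assigned to $j$ contribute at most $10\sum_{k'=j}^{j+q}\mu_{k'}+\base(H_j)+4L_jW_j$, where we used $K\le\mu_j$.

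The real intervals $(z_j-L_j/2,z_j]$ are disjoint for different $j$. If period $t$ is counted in $W_j$, then the real interval $(e(t),t]$ contains $(z_j-L_j/2,z_j]$. Therefore $\sum_jL_jW_j\le2\,\base([\tau_0,T])\le2f$. Also, $\sum_j\base(H_j)\le2f$. By Lemma~\ref{lem:mu}, the total is at most $60f+2f+8f$.
\end{proof}

\subsection{Step 5: Overlapping pieces}

For $k=1-m,\ldots,\nu-1$, define the {\em piece} $P_k=[u_k,v_k]$, where
\[ v_k=\min\{\tau_{k+m}-1,T\}\qquad\text{and}\qquad u_k\in[\tau_{k-1},\tau_k]\ . \]
We will fix $u_k$ in Section~\ref{subsec:views}; the next lemma holds for any choice. Pieces with different indices or different retailers are regarded as distinct, even if they coincide as intervals. For a piece $P=[u,v]$, let $\kappa_P=K$ if $u=\tau_0$, and $\kappa_P=0$ otherwise. Our rounding errors will be measured against
\[ A_P~=~\kappa_P+R(e,P)+U_P\ ,\qquad\text{where}\qquad U_P=\sum_{t\in P}w_t\cdot(v-e(t))\ . \]

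\begin{lemma}\label{lem:pieces}
Summing over the pieces of retailer $i$,
\[ \Big|R_i(X)-\frac1m\sum_PR(e,P)\Big|~\le~\frac{71}m\cdot f_i(X)\qquad\text{and}\qquad\sum_PA_P~\le~10m^22^m\cdot f_i(X)\ . \]
\end{lemma}
\begin{proof}
Telescoping the definition of $\eta_k$ along each residue class modulo $m$, and adding up the $m$ classes, gives
\[ mR^*~=~\sum_{k=1-m}^{\nu-1}R[\tau_k,\tau_{k+m})+\sum_{k=1}^{\nu-1}\eta_k\ . \]
By Claim~\ref{clm:basic}(a) and Lemma~\ref{lem:cut}, it follows that $\sum_PR(e,P)\ge mR^*-70f$. Pieces whose indices are congruent modulo $m+1$ are disjoint, so Claim~\ref{clm:basic}(a) also gives $\sum_PR(e,P)\le(m+1)R^*$. Together with Lemma~\ref{lem:cap}, this proves the first inequality.

Every period lies in at most $m+1$ pieces, and hence $\sum_P(\kappa_P+R(e,P)+\base(P))\le(m+1)f$. The remaining part of $A_{P_k}$ is $\sum_{t\in P_k}w_t(v_k-t)$. If $t\in P_k\cap S_j$, then $j\ge k-1$, and since lengths at most double, $v_k-t<2^{m+1}\ell_j$. By \eqref{eq:mu} and Lemma~\ref{lem:mu}, these parts sum to at most
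\[ (m+1)\,2^{m+1}\sum_j\ell_jw(S_j)~\le~(m+1)\cdot6m2^mf\ . \]
Finally, $(m+1)(1+6m2^m)\le10m^22^m$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Short Summary of the Warehouse Orders}\label{sec:summary}

In this section we prove Theorem~\ref{thm:ptas}. Let $\delta=1/(m^22^m)$ and $Q=2/\delta$.

\subsection{Technical overview}

For a piece that ends in period $v$, we partition $[0,v]$ into $O(Q\log T)$ buckets, whose lengths grow with their distance from $v$ (Section~\ref{subsec:views}). Up to a small error, the piece depends only on the {\em first} warehouse order in each bucket (Section~\ref{subsec:flatten}). Storing these first orders exactly would take about $Q\log^2T$ bits, which gives only a quasi-polynomial algorithm.

We therefore split each bucket into $O(Q)$ cells, and store only the cell that contains its first order (Section~\ref{subsec:labels}). The cells are common to all retailers, and they depend on what has been stored for earlier buckets. An individual piece may be evaluated poorly, but the total error over all pieces is small (Section~\ref{subsec:error}). Section~\ref{subsec:dp} gives the dynamic program.

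\subsection{Views and buckets}\label{subsec:views}

For $v\in[0,T]$ and $j\ge0$, let $a_j(v)$ be the largest multiple of $Q2^j$ that does not exceed $\max\{0,v-Q2^j\}$. For $j\geq1$, if $p=\lfloor v/(Q2^{j-1})\rfloor$, then $a_{j-1}(v)=Q2^{j-1}\max\{0,p-1\}$ and $a_j(v)=Q2^j\max\{0,\lfloor p/2\rfloor-1\}$. It follows that
\begin{equation}\label{eq:aj}
0\le a_{j-1}(v)-a_j(v)\le Q2^j\ ,\quad\text{and $a_j(v)$ is a non-decreasing function of $a_{j-1}(v)$.}
\end{equation}

The {\em view} of $v$ is the following partition of $[0,v]$. The interval $[a_0(v),v]$ is split into singletons, and for each $j\ge1$, the interval $[a_j(v),a_{j-1}(v))$ is split into intervals of length $2^j$. This is possible because $Q$ is even. A {\em bucket} is an interval that appears in the view of some $v\in[0,T]$. Let $\beta_v(t)$ be the left endpoint of the bucket that contains $t$ in the view of $v$. A bucket of length $2^j$ with left endpoint $b$ is {\em live} in period $t$ if $a_j(t)\le b\le t$.

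\begin{lemma}\label{lem:views}
Views have the following properties.
\begin{enumerate}
\item[(a)] $t-\beta_v(t)\le\delta\cdot(v-t)$ for all $t\in[0,v]$.
\item[(b)] The buckets to the left of a non-singleton bucket $B$ are the same in all views that contain $B$. We call them the {\em predecessors} of $B$. Whenever $B$ is live, so are its predecessors.
\item[(c)] The periods in which a bucket $B$ is live form an interval. This interval starts at the left endpoint of $B$, contains $B$, and contains every $v$ whose view includes $B$.
\item[(d)] At most $2Q(\log_2T+1)$ buckets are live in any period.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is trivial for singletons. If $t$ lies in a bucket of length $2^j\geq2$, then $t<a_{j-1}(v)\le v-Q2^{j-1}$, so $t-\beta_v(t)<2^j<\delta(v-t)$.

For (b), let $B$ belong to the view of $v$, with length $2^j\ge2$ and left endpoint $b$. By \eqref{eq:aj}, $a_j(v)$ is the largest multiple of $Q2^j$ that does not exceed $b$, and it determines $a_{j'}(v)$ for all $j'\ge j$. Hence $B$ determines the buckets to its left. If $B$ is live in period $t$, then $a_j(t)\le a_j(v)$, and so $a_{j'}(t)\le a_{j'}(v)$ for all $j'\ge j$. A predecessor has length $2^{j'}$ for some $j'\ge j$ and a left endpoint in $[a_{j'}(v),b)$, so it is live as well.

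Parts (c) and (d) hold because $a_j(t)$ is non-decreasing in $t$, is at most $\max\{0,t-Q2^j\}$, and is greater than $t-2Q2^j$.
\end{proof}

\paragraph{Aligning the pieces.} The view of a piece $[u,v]$ is the view of $v$. We now fix $u_k=\tau_0$ for $k\le0$, and $u_k=\beta_{v_k}(\tau_k)$ for $k\ge1$. This choice is allowed, since
\[ \tau_k-\beta_{v_k}(\tau_k)~\le~\delta(v_k-\tau_k)~\le~\delta2^m\ell_k~\le~\ell_{k-1}\ . \]
As a result,
\begin{equation}\label{eq:aligned}
\text{every piece $P$ starts at the left endpoint of a bucket in its view, or has $\kappa_P=K$.}
\end{equation}
Whenever we discuss a piece, the symbols $K$, $w$, $\gamma$, and $e$ refer to its retailer.

\subsection{Flattening the buckets}\label{subsec:flatten}

For a piece $P=[u,v]$, define the non-decreasing function
\[ e^\flat_P(t)~=~(1-\gamma)\cdot\beta_v(t)+\gamma\cdot\beta_v(\pi(t))\ ,\qquad t\in[0,v]\ . \]
Applying Lemma~\ref{lem:views}(a) to $t$ and to $\pi(t)$ gives
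\begin{equation}\label{eq:flat}
0~\le~e(t)-e^\flat_P(t)~\le~\delta\cdot(v-e(t))\ .
\end{equation}

\begin{lemma}\label{lem:flat}
$|R(e^\flat_P,P)-R(e,P)|\le\delta A_P$.
\end{lemma}
\begin{proof}
By \eqref{eq:flat}, replacing $e$ with $e^\flat_P$ lowers the cost of any plan by at most $\delta U_P$. It raises the cost of a plan $Y$ by at most
\[ \delta\sum_{t\in P}w_t\big(v-e(s_Y(t))\big)~=~\delta U_P+\delta\sum_{t\in P}w_t\big(e(t)-e(s_Y(t))\big)\ , \]
which is at most $\delta A_P$ when $Y$ is optimal for $e$.
\end{proof}

A bucket $B$ is {\em occupied} if it intersects $X\cup\{0\}$, and then $x_B$ denotes the first period in this intersection. Consider a bucket $B=[b,b')$ in the view of $P$. Let $b^-$ be the left endpoint of the last occupied bucket before $B$ in this view, or $0$ if there is none. Put
\[ \lambda_{P,B}=(1-\gamma)\,b+\gamma\,b^-\qquad\text{and}\qquad J_{P,B}=\gamma\,(b-b^-)=b-\lambda_{P,B}\ . \]
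If $B$ is unoccupied, then $e^\flat_P=\lambda_{P,B}$ on $B$. If $B$ is occupied, then
\begin{equation}\label{eq:jump}
e^\flat_P(t)~=~\lambda_{P,B}+J_{P,B}\cdot\ind{t\ge x_B}\ ,\qquad t\in B\ .
\end{equation}
It remains to round the location $x_B$ of this jump.

\subsection{Adaptive cells and labels}\label{subsec:labels}

We will partition each bucket $B$ into intervals called {\em cells}. The {\em label} of $B$ is ``empty'' if $B$ is unoccupied, and otherwise it is the index of the cell that contains $x_B$. In the latter case, let $\theta_B\ge x_B$ be the last period of this cell. For a piece $P$, let $\hat e_P$ be obtained from $e^\flat_P$ by replacing $x_B$ with $\theta_B$ in \eqref{eq:jump}, for every occupied bucket in its view. This function is non-decreasing, and $\hat e_P\le e^\flat_P$.

For a piece $P=[u,v]$, a non-decreasing function $e'$, and $t\le v+1$, define the prefix cost
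\[ C_P(e',t)~=~\begin{cases}0\ ,&t\le u\ ,\\ \kappa_P+R(e',[u,t))\ ,&t>u\ .\end{cases} \]
It is non-decreasing in $t$, by Claim~\ref{clm:basic}(a).

\paragraph{Defining the cells.} A singleton bucket is a single cell. We treat the other buckets in order of their left endpoints. Let $B=[b,b')$ be such a bucket, and let $P$ be a piece whose view contains $B$. The labels of the predecessors of $B$ already determine $\lambda_{P,B}$, $J_{P,B}$, and the values of $\hat e_P$ on $[0,b)$. Let $e^\circ_{P,B}$ equal $\hat e_P$ on $[0,b)$ and $\lambda_{P,B}$ on $B$. These are the dates that we would use if $B$ were unoccupied. For $t\in[b,b']$, define
\[ \Phi_{P,B}(t)=C_P(e^\circ_{P,B},t)\qquad\text{and}\qquad\Lambda_{P,B}(t)=\min\big\{2K,\ J_{P,B}\cdot w(P\cap[t,b'))\big\}\ . \]
The first function is non-decreasing, and will bound the loss from delaying the jump. The second is non-increasing, and will bound the gain. Summing over the pieces of {\em all} retailers whose views contain $B$, let
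\[ \Psi_B(t)=\sum_P\big(\Phi_{P,B}(t)-\Lambda_{P,B}(t)\big)\qquad\text{and}\qquad\Gamma_B=\Psi_B(b')-\Psi_B(b)\ . \]

The first cell of $B$ is $\{b\}$. The other periods $t\in B$ are grouped into cells according to the value of $\lfloor(\Psi_B(t)-\Psi_B(b))/(\delta\Gamma_B)\rfloor$; they form one cell if $\Gamma_B=0$. Since $\Psi_B$ is non-decreasing, the cells are intervals. There are at most $1/\delta+2$ cells, and hence at most $Q$ possible labels. Given the labels of the predecessors of $B$, its cells can be computed in polynomial time without any other information about $X$.

\subsection{The rounding error}\label{subsec:error}

Call a bucket $B=[b,b')$ {\em active} if it is occupied and $x_B>b$. Active buckets are not singletons. Every other occupied bucket has $\theta_B=x_B=b$ and causes no error. By construction, active buckets satisfy
\begin{equation}\label{eq:cell}
\Psi_B(\theta_B)-\Psi_B(x_B)~\le~\delta\,\Gamma_B\ .
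\end{equation}
In the next three claims, we fix a piece $P=[u,v]$ and omit the subscript $P$. Sums over $B$ range over the active buckets in its view.

\begin{claim}\label{clm:up}
$R(\hat e,P)\le R(e^\flat,P)+\sum_B\big(\Phi_B(\theta_B)-\Phi_B(x_B)\big)$.
\end{claim}
\begin{proof}
Let $Z=\bigcup_B[x_B,\theta_B)$, so that $\hat e=e^\flat$ outside $Z$. Let $\sigma(t)=C(\hat e,t+1)-C(\hat e,t)\ge0$. Since $\hat e=e^\circ_B$ on $[0,\theta_B)$, the sum in the claim equals $\sum_{t\in Z}\sigma(t)$.

Take an optimal plan for $e^\flat$, and let $[s,s')$ be the interval served by one of its orders. Let $a$ be the first period of $[s,s')$ outside $Z$, or $a=s'$ if there is none. Then
\[ C(\hat e,a)-C(\hat e,s)~\le~\sum_{t\in Z\cap[s,s')}\sigma(t)\ . \]
If $a<s'$, we can extend an optimal plan for $[u,a)$ by an order at $a$. Since $\hat e\le e^\flat$ and $\hat e(a)=e^\flat(a)\ge e^\flat(s)$, this gives
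\[ C(\hat e,s')-C(\hat e,a)~\le~K+\sum_{t\in[s,s')}w_t\big(e^\flat(t)-e^\flat(s)\big)\ , \]
which also holds trivially if $a=s'$.

For the first order $s=u$, the term $K$ can be replaced with $\kappa$. If $a=u$, this follows from the definition of $C$. If $a>u$, then $u\in Z$, so $u$ is not the left endpoint of its bucket, and $\kappa=K$ by \eqref{eq:aligned}. Summing over the orders of the plan yields $\kappa+R(\hat e,P)\le\kappa+R(e^\flat,P)+\sum_{t\in Z}\sigma(t)$.
\end{proof}

\begin{claim}\label{clm:down}
$R(e^\flat,P)\le R(\hat e,P)+\sum_B\big(\Lambda_B(x_B)-\Lambda_B(\theta_B)\big)$.
\end{claim}
\begin{proof}
We transform $\hat e$ into $e^\flat$ one bucket at a time, by moving the jump from $\theta_B$ back to $x_B$. All intermediate functions are non-decreasing. It suffices to show that the step for $B=[b,b')$ increases the optimal cost by at most $\Lambda_B(x_B)-\Lambda_B(\theta_B)$.

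If $\theta_B\le u$, nothing changes on $P$. Otherwise, let $x=\max\{x_B,u\}$. On $P$, the step raises the dates in $[x,\theta_B)$ by $J_B$, and afterwards all periods of $[x,b')\subseteq P$ have date $\lambda_B+J_B$. Let $Y$ be an optimal plan before the step.

\medskip\noindent{\em Case 1: $J_B\cdot w([\theta_B,b'))>K$.} Orders before $\theta_B$ have date at most $\lambda_B$, so by Claim~\ref{clm:basic}(c), $Y$ has an order in $[\theta_B,b')$. Move the first such order to $x$, merging it with any order that is already there. After the step, the periods in $[x,b')$ pay nothing, and all other periods pay what they did before. The cost does not increase.

\medskip\noindent{\em Case 2: $J_B\cdot w([\theta_B,b'))\le K$.} Keeping $Y$ increases the cost by at most $J_B\cdot w([x,\theta_B))$. Using $Y\cup\{x\}$ increases it by at most $K$. Since $\Lambda_B(\theta_B)\le K$, the smaller of these two amounts is at most
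\[ \min\big\{2K-\Lambda_B(\theta_B),\ J_B\cdot w([x,\theta_B))\big\}~=~\Lambda_B(x_B)-\Lambda_B(\theta_B)\ .\qedhere \]
\end{proof}

The next claim keeps the errors from accumulating over the $O(Q\log T)$ buckets of a view.

\begin{claim}\label{clm:range}
$\sum_B\big(\Phi_B(b')-\Phi_B(b)+\Lambda_B(b)\big)\le3\kappa+R(\hat e,P)+2R(e^\flat,P)+2U$, where $B=[b,b')$.
\end{claim}
\begin{proof}
We have $\Phi_B(b)=C(\hat e,b)$. Since $\hat e-e^\circ_B$ is non-decreasing on $[0,b')$, Claim~\ref{clm:basic}(b) gives $\Phi_B(b')\le C(\hat e,b')$. The buckets of a view are disjoint, so
\[ \sum_B\big(\Phi_B(b')-\Phi_B(b)\big)~\le~C(\hat e,v+1)~=~\kappa+R(\hat e,P)\ . \]

Now let $Y$ be an optimal plan for $e^\flat$. If $B$ contains a paid order of $Y$, we use $\Lambda_B(b)\le2K$. If $b<u<b'$, then $\Lambda_B(b)\le2K=2\kappa$ by \eqref{eq:aligned}. In every other case, each $t\in P\cap B$ has $s_Y(t)\le b<x_B$, and therefore $t-e^\flat(s_Y(t))\ge b-\lambda_B=J_B$. Hence
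\begin{align*}
\sum_B\Lambda_B(b)~&\le~2\kappa+2K(|Y|-1)+\sum_{t\in P}w_t\big(t-e^\flat(s_Y(t))\big)\\
&\le~2\kappa+2R(e^\flat,P)+\sum_{t\in P}w_t\big(t-e^\flat(t)\big)\ .
\end{align*}
By \eqref{eq:flat}, the last sum is at most $(1+\delta)U\le2U$.
\end{proof}

\paragraph{The surrogate objective.} With $P$ ranging over the pieces of all retailers, define
\[ \hat F(X)~=~\sum_{r\in X}K_{0,r}+\sum_{i\in[n]}K_i+\sum_{t\in[T]}\sum_{i\in[n]}g_id_{it}\cdot(t-\pi(t))+\frac1m\sum_PR(\hat e_P,P)\ . \]

\begin{lemma}\label{lem:surrogate}
$|\hat F(X)-F(X)|\le\frac{141}m\cdot F(X)$ for every feasible set $X$.
\end{lemma}
\begin{proof}
Let $A=\sum_PA_P$, and let ${\cal E}=\sum_B(\Psi_B(\theta_B)-\Psi_B(x_B))$, where $B$ now ranges over all active buckets. By Claims~\ref{clm:up} and~\ref{clm:down},
\[ \sum_P\big|R(\hat e_P,P)-R(e^\flat_P,P)\big|~\le~{\cal E}\ . \]
Since $\Lambda_{P,B}(b')=0$, this inequality, Claim~\ref{clm:range}, and Lemma~\ref{lem:flat} give
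\[ \sum_B\Gamma_B~\le~{\cal E}+\sum_P\big(3\kappa_P+3R(e^\flat_P,P)+2U_P\big)~\le~{\cal E}+3(1+\delta)A~\le~{\cal E}+4A\ . \]
By \eqref{eq:cell}, ${\cal E}\le\delta({\cal E}+4A)$, and hence ${\cal E}\le6\delta A$. Applying Lemma~\ref{lem:flat} once more, followed by the second part of Lemma~\ref{lem:pieces}, we get
\[ \sum_P\big|R(\hat e_P,P)-R(e,P)\big|~\le~7\delta A~\le~70\sum_{i\in[n]}f_i(X)\ . \]
The result now follows from \eqref{eq:split} and the first part of Lemma~\ref{lem:pieces}.
\end{proof}

\subsection{The dynamic program}\label{subsec:dp}

We minimize $\hat F$ by computing a shortest path in a graph with layers $t=-1,0,\ldots,T$.

\paragraph{States.} A state in layer $t\geq0$ consists of a period $\rho\in[0,t]$, which stands for $\pi(t)$, and a label for every bucket that is live in period $t$. By Lemma~\ref{lem:views}(b), the state contains the labels of all predecessors of these buckets, so we can compute their cells from left to right. We discard a state if one of its labels names a cell that does not exist. Layer $-1$ has one state, with $\rho=-1$ and no labels.

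\paragraph{Arcs.} There is an arc from a state in layer $t-1$ with period $\rho$ to a state in layer $t$ with period $\rho'$ when the following conditions hold:
\begin{enumerate}
\item $\rho'\in\{\rho,t\}$, and $\rho'>0$ if some retailer has positive demand in period $t$.
\item The two states agree on the labels of all buckets that are live in both periods.
\item For every bucket $B=[b,b')$ that contains $t$: if $\rho<b$ and $\rho'=t$, then the label of $B$ names the cell that contains $t$; and if $t=b'-1$ and $\rho'<b$, then the label of $B$ is ``empty''.
\end{enumerate}
Thus the label of a bucket is guessed when the bucket begins, and is verified by the time it ends. Arcs into layer $0$ have length zero. For $t\ge1$, the length of the arc is
\[ K_{0,t}\cdot\ind{\rho'=t}+\sum_{i\in[n]}g_id_{it}\cdot(t-\rho')+\frac1m\sum_{P\text{ ending at }t}R(\hat e_P,P)\ . \]
By Lemma~\ref{lem:views}(c), all buckets in the view of $t$ are live in period $t$. The state therefore determines $\hat e_P$ for these pieces, and the length can be computed in polynomial time.

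\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
Every feasible set $X$, together with its labels, defines a path from layer $-1$ to layer $T$. Conversely, such a path defines the feasible set $X$ of periods $t\ge1$ with $\rho'=t$. By condition~2 and Lemma~\ref{lem:views}(c), the path gives each bucket a single label. We claim that this is its true label under $X$, by induction on left endpoints. Indeed, once the predecessors of a bucket have their true labels, its cells are the true ones, and condition~3 forces its label. Hence the length of the path is $\hat F(X)-\sum_iK_i$, and a shortest path yields a minimizer $\hat X$ of $\hat F$.

Let $X^*$ be optimal for $F$. Since $141/m\le\eps/3$, Lemma~\ref{lem:surrogate} gives
\[ F(\hat X)~\le~\frac{\hat F(\hat X)}{1-\eps/3}~\le~\frac{\hat F(X^*)}{1-\eps/3}~\le~\frac{1+\eps/3}{1-\eps/3}\cdot F(X^*)~\le~(1+\eps)\cdot F(X^*)\ . \]
We return $\hat X$, along with an optimal policy for each retailer given $\hat X$.

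By Lemma~\ref{lem:views}(d), each layer has at most $(T+1)\cdot Q^{2Q(\log_2T+1)}=T^{O(Q\log Q)}$ states, where $Q\log Q=2^{O(1/\eps)}$. There are at most $n(T+m)$ pieces, and each pair of states is processed in time polynomial in $|{\cal I}|$ and $Q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Matching Lower Bounds}\label{sec:lower}

In this section we prove Theorems~\ref{thm:lower} and~\ref{thm:apx}. Gap-ETH \citep{Dinur16,ManurangsiR17} asserts that, for some constants $c',\zeta'>0$, no $O(2^{c'N})$-time algorithm can distinguish satisfiable 3-CNF formulas with $N$ variables and $O(N)$ clauses from those in which at most a $(1-\zeta')$-fraction of the clauses can be satisfied. The gap-preserving reduction of \citet{PapadimitriouY91} from Max-3SAT to bounded-degree vertex cover has linear size. Together with the PCP theorem \citep{AroraLMSS98}, it gives the following standard fact, where $\vc(G)$ is the minimum size of a vertex cover.

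\begin{fact}\label{fact:vc}
There are constants $\bar d$ and $\zeta>0$ such that it is NP-hard to approximate $\vc(G)$ within factor $1+\zeta$ on $N$-vertex graphs whose degrees lie in $[1,\bar d\,]$. Under Gap-ETH, these constants can be chosen so that, for some $c_0>0$, this task cannot be done in $O(2^{c_0N})$ time.
\end{fact}

For $V\subseteq[N]$, let $\mathrm{unc}(V)$ be the number of edges with no endpoint in $V$. We will use the identity $\vc(G)=\min_V\{|V|+\mathrm{unc}(V)\}$. In the graphs above, the numbers of vertices and edges are both $O(\vc(G))$.

\subsection{An item that represents an edge}

The following item incurs a penalty when neither of two given periods has a joint order. The gaps between its demands can grow only by a factor of $2$ at a time, but they can shrink abruptly.

\begin{lemma}\label{lem:gadget}
Let $p\ge4$ be even, and let $t_0<\cdots<t_p$ be periods whose gaps $\Delta_j=t_j-t_{j-1}$ satisfy $\Delta_j\le2\Delta_{j-1}$ for $2\le j<p$, and $\Delta_p\le\Delta_{p-1}$. For $\alpha>0$, consider an item with $K_i=3$ and $h_i=1$ whose demand is $\alpha/\Delta_1$ at $t_1$, $2/\Delta_j$ at $t_j$ for $2\le j<p$, $3/\Delta_p$ at $t_p$, and zero elsewhere. Suppose that $X$ contains $t_0$ and $t_2,\ldots,t_{p-1}$, and has no period strictly between $t_0$ and $t_1$ or strictly between $t_{p-1}$ and $t_p$. Then
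\[ f_i(X)~=~\frac{5p}2+1+\alpha\cdot\ind{t_1\notin X}+\ind{t_1\notin X\text{ and }t_p\notin X}\ . \]
\end{lemma}
\begin{proof}
By Section~\ref{subsec:dates}, a policy is given by a set of indices in $[p]$, called {\em leaders}, that includes $1$. A leader pays $3$ for its order. In addition, each index $j$ pays its demand times $t_j-\pi(t_{j'})$, where $j'\le j$ is the most recent leader.

Index $1$ pays $3+\alpha\cdot\ind{t_1\notin X}$. Call $j\in[2,p-1]$ {\em cheap} if $j$ is not a leader, $j-1$ is a leader, and $t_{j-1}\in X$. In the range $[2,p-1]$, cheap indices pay $2$, leaders pay $3$, and all other indices pay at least $2(\Delta_j+\Delta_{j-1})/\Delta_j\ge3$. Index $p$ always pays at least $3$. It pays at least $6$ if $t_p\notin X$ and $p-1$ is not a leader.

No two cheap indices are consecutive, so there are at most $p/2-1$ of them. This gives a lower bound of $3p-(p/2-1)+\alpha\cdot\ind{t_1\notin X}$. Suppose that $t_1,t_p\notin X$. Then index $2$ is not cheap, so having $p/2-1$ cheap indices forces $p-1$ to be cheap, in which case $p$ pays at least $6$. The lower bound therefore increases by at least $1$.

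These bounds are attained. If $t_1\in X$, take the odd indices as leaders. If $t_p\in X$, take $1$ and the even indices. Otherwise, take $1$, $p-1$, and the even indices below $p$.
\end{proof}

\subsection{The dependence on the accuracy}

\paragraph{The time axis.} Let $G$ be a graph on $[N]$ as in Fact~\ref{fact:vc}. Fix an integer $k\ge1$, and let $M=2^k$. Define periods $0=z_0<z_1<\cdots<z_{4N}=T$ by
\[ z_a-z_{a-1}~=~2^{\lfloor(4N-a)/M\rfloor}\ . \]
These spacings are non-increasing, and they halve every $M$ steps. In particular, $T\le4N\cdot2^{4N/M}$. Vertex $u$ corresponds to period $z_{4u}$. The periods $z_a$ with $a$ not divisible by $4$ are called {\em anchors}.

\paragraph{The items.} Every joint order costs $2$, and every item has $K_i=3$ and $h_i=1$. Let $\alpha=1/(\bar d+1)$. There are three kinds of items.
\begin{itemize}
\item For each anchor, there is an item whose only demand is $2$ units in that period.
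\item For each vertex $u$, there is an item whose only demand is $(1-\alpha n_u)/(z_{4u}-z_{4u-1})$ units at $z_{4u}$, where $n_u$ is the number of neighbors $v>u$.
\item For each edge $\{u,v\}$ with $u<v$, there is an item as in Lemma~\ref{lem:gadget}. Its periods $t_0<\cdots<t_p$ are the periods $z_a$ for the following indices $a$: the index $4u-1$; all indices $4u-1+2^j$ with $0\le j\le k+1$ that are smaller than $4v-1$; the indices $4v-1$ and $4v$; and also $4v-2$, if this is needed to make $p$ even.
\end{itemize}
For an edge item, $t_1=z_{4u}$, $t_p=z_{4v}$, all other $t_j$ are anchors, and $4\le p\le k+5$.

Let us verify the conditions on the gaps. Since spacings are non-increasing, $\Delta_j\le2\Delta_{j-1}$ whenever the step between indices at most doubles. These steps begin $1,1,2,4,\ldots$. The step that reaches $4v-1$ is either at most twice the previous one, or follows a step of $M$. In the latter case, the entire remaining horizon is no longer than the previous gap, because spacings halve every $M$ steps. Inserting $4v-2$ shortens this step and appends a step of $1$. The final step is $1$, so $\Delta_p\le\Delta_{p-1}$.

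\begin{lemma}\label{lem:reduction}
The optimal cost is $F_0+\vc(G)$, where $F_0$ is easily computable and $F_0\le c_1k\cdot\vc(G)$ for a constant $c_1$ that depends only on $\bar d$.
\end{lemma}
\begin{proof}
A joint order in a period with no demand can be postponed at no extra cost, so we may assume that $X\subseteq\{z_1,\ldots,z_{4N}\}$. Adding a missing anchor to $X$ costs $2$ and saves its item at least $2$. We may therefore assume that $X$ consists of all anchors and the periods $\{z_{4u}:u\in V\}$, for some $V\subseteq[N]$.

Each $u\in V$ costs $2$. By Lemma~\ref{lem:gadget}, each $u\notin V$ costs $\alpha n_u+(1-\alpha n_u)=1$, and each uncovered edge costs an additional $1$. The remaining costs do not depend on $V$: they are $5$ per anchor, $3$ per vertex, and $5p/2+1=O(k)$ per edge. Hence $F(X)=F_0+|V|+\mathrm{unc}(V)$, with $F_0=O(kN)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
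Given a sufficiently small $\eps$, let $k$ be the largest integer with $\eps(c_1k+1)\le\zeta$. Then $k=\Omega(1/\eps)$. By Lemma~\ref{lem:reduction}, subtracting $F_0$ from the cost of a $(1+\eps)$-approximate policy gives a number between $\vc(G)$ and $(1+\zeta)\cdot\vc(G)$.

The instance has size $N^{O(1)}\cdot2^{4N/M}$ and can be constructed within this time. An $O(|{\cal I}|^{\xi})$-time algorithm, for a constant $\xi\ge1$, would therefore approximate $\vc(G)$ in $N^{O(\xi)}\cdot2^{4\xi N/M}$ time. By Fact~\ref{fact:vc}, we must have $\xi\ge c_0M/4=2^{\Omega(1/\eps)}$.
\end{proof}

\subsection{Binary time indices and a third level}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
For part~1, use the construction above with $k=1$. There are $4N$ periods of positive demand, and all numbers have $O(N)$ bits. The result follows from Lemma~\ref{lem:reduction} and Fact~\ref{fact:vc}.

For part~2, let an order cost $1$, plus $2$ for each family involved, plus $3$ for each item involved. All holding rates are $1$. A solution consists of a set $X$ of ordering periods and a subset $X_\phi\subseteq X$ for each family $\phi$. Its cost is
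\[ |X|+\sum_\phi\Big(2|X_\phi|+\sum_{i\in\phi}f_i(X_\phi)\Big)\ . \]

Let $L=2N$, $T=7L$, and $y_u=6L+2u$ for $u\in[N]$. To {\em anchor} a family at a period, we give it an item whose only demand is $3$ units in that period. We may then assume that the family orders in this period, since adding the order costs at most $3$ and saves at least $3$. One auxiliary family is anchored at $2L$ and $5L$. Each edge $\{u,v\}$ has its own family, anchored at $L$, $3L$, $4L$, $6L$, $y_u-1$, and $y_v-1$. This family has five more items. Two of them have a single demand of $2$ units, at $y_u$ and at $y_v$, respectively. The other three are as in Lemma~\ref{lem:gadget}, with $p=4$ and the periods
\[ (L,2L,3L,4L,5L)\ ,\qquad(L,2L,4L,y_u-1,y_u)\ ,\qquad(4L,5L,6L,y_v-1,y_v)\ , \]
where $\alpha$ equals $\frac12$, $\frac12$, and $1$, respectively.

Orders in periods with no demand at all can be postponed. An order of the family of $\{u,v\}$ at $y_{u'}-1$ or $y_{u'}$, for $u'\notin\{u,v\}$, can be dropped, because the next demand of this family, if there is one, is at one of its anchors. The auxiliary family needs only its anchors. We may thus assume that $X$ consists of $L,2L,\ldots,6L$, all periods $y_u-1$, and $\{y_u:u\in V\}$ for some $V\subseteq[N]$. The family of $\{u,v\}$ only has to decide on the four periods along the path
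\[ y_u\ -\ 2L\ -\ 5L\ -\ y_v\ . \]

Each of $y_u$ and $y_v$ costs this family $2$ whether or not it is chosen, but it can be chosen only if it belongs to $X$. By Lemma~\ref{lem:gadget}, each of $2L$ and $5L$ costs $2$ if chosen and $1$ otherwise, and each edge of the path with no chosen endpoint costs $1$. Up to an additive constant, the optimal cost of the family is therefore $1$ if $V\cap\{u,v\}\ne\emptyset$, and $2$ otherwise. The total cost is $F_0'+|V|+\mathrm{unc}(V)$, for an easily computable $F_0'=O(N)$. Hence the optimum is $F_0'+\vc(G)$, and Fact~\ref{fact:vc} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding Remarks}

We close with three questions that this work leaves open.

\paragraph{Faster algorithms for moderate accuracy?} The scheme of Theorem~\ref{thm:ptas} is far from practical, and Theorem~\ref{thm:lower} suggests that this is unavoidable for small $\eps$. The lower bound does not rule out a low-degree polynomial algorithm with a ratio such as $1.1$. It would also be useful to know which restrictions on the demands, weaker than stationarity, allow for an EPTAS.

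\paragraph{Backlogging and capacities?} The identity \eqref{eq:split} uses the facts that demand is met on time and that orders are uncapacitated. We do not know whether our approach extends to backlogging with arbitrary penalty rates, or to order capacities.

\paragraph{The best ratio for deeper systems?} By Theorem~\ref{thm:apx}, approximation schemes end at two levels of ordering costs, unless $\mathrm{P}=\mathrm{NP}$. The hardness factor that our reduction gives is very close to $1$. Determining the best achievable ratio for three or more levels with linear holding costs remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
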